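# Hamiltonian circle actions on six-manifolds with $b_2=1$ are standard

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed connected symplectic six-manifold with $b_2=1$ and an effective Hamiltonian circle action is, after rescaling, equivariantly symplectomorphic to $\mathbb{CP}^3$, the quadric, $V_5$ or $V_{22}$ with a holomorphic circle action. This was known for semi-free actions and, by a theorem of McDuff, for the two actions with the fixed point data of $V_5$ and $V_{22}$. In particular, every symplectic circle action on $\mathbb{CP}^3$ or on the quadric threefold is symplectically conjugate to a linear one.

## 1. Introduction

We call the following Kähler manifolds with effective circle action the *models*:

- $\mathbb{CP}^3$, with the action induced by weights $a_0\le a_1\le a_2\le a_3$ on $\mathbb C^4$;
- the quadric $Q=\{x_0^2+x_1x_{-1}+x_2x_{-2}=0\}\subset\mathbb{CP}^4$, with weights $0,\pm a,\pm b$ on $x_0,x_{\pm1},x_{\pm2}$, where $0\le a\le b$;
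- the Fano threefold $V_5$ and the Mukai–Umemura threefold $V_{22}$ [MU], with a maximal circle of $SO(3)$.

We give $\mathbb{CP}^3$ and $Q$ their homogeneous Kähler forms, and $V_5$ and $V_{22}$ invariant Kähler forms.

Throughout, $(M,\omega)$ is a closed connected symplectic six-manifold with $b_2(M)=1$ and an effective Hamiltonian circle action. In her work on the symplectic Petrie conjecture, Tolman determined the possible fixed point data.

**Theorem (Tolman [To, Theorem 2]).** *There are a model $N$ and an orientation-preserving diffeomorphism $f:M^{S^1}\to N^{S^1}$ such that $TM|_{M^{S^1}}\cong f^*TN$ as equivariant complex vector bundles.*

H. Li [Li] gave another proof for isolated fixed points. It remained to decide whether $M$ is itself a model. This was known in two situations.

- McDuff [M1, Theorem 1.1] proved it when $N$ is $V_5$ or $V_{22}$.
- For semi-free actions it follows from Cho's classification [Cho]. That work uses a uniqueness theorem of Gonzalez [Go], corrected by Kessler and Wardenski [KW].

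Up to reversing the circle, these results cover five models. There are weaker conclusions under other extra hypotheses. Li, Olbermann and Stanley [LOS] study the equivariant diffeomorphism type when there are two fixed components. Charton and Kessler [CK] determine the diffeomorphism type of monotone six-manifolds with a Hamiltonian GKM action.

We settle all remaining cases. They form a three-parameter family of actions modelled on $\mathbb{CP}^3$ and a two-parameter family modelled on $Q$.

**Theorem A.** *After multiplying $\omega$ by a positive constant, $M$ is equivariantly symplectomorphic to the model $N$ with the same fixed point data.*

No assumption is made on the fixed set or on the stabilizers. The four underlying manifolds are simply connected and have distinct cohomology rings, so we obtain the following.

**Corollary B.**

1. *$M$ has an invariant $\omega$-compatible complex structure making it a Fano threefold. Thus the Fine–Panov conjecture [FP] holds for $b_2=1$ with "equivariantly symplectomorphic" in place of "diffeomorphic".*
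2. *A symplectic form on $\mathbb{CP}^3$, $Q$, $V_5$ or $V_{22}$ that is invariant under a nontrivial circle action is symplectomorphic to a multiple of the standard form.*
3. *Every symplectic circle action on the standard $\mathbb{CP}^3$ (respectively $Q$) is conjugate, by a symplectomorphism, into $PU(4)$ (respectively $SO(5)$).*

**Method.** As in [Go, M1, KW], we build an isomorphism one critical level at a time. Those papers require all reduced spaces to be *rigid*, which includes connectedness of their symplectomorphism groups. Here the reduced spaces form infinite families of orbifolds, often with non-isolated singularities.

We show that a non-extremal critical level can be crossed without rigidity. It suffices to isotope a single point or curve in the reduced space (§3). A Kähler form of inflation in the model, together with the convexity of taming forms as used in [M2], does the rest (§5). Connectedness of an automorphism group is needed only at the maximum (§4). The proof does not use the earlier uniqueness theorems.

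## 2. Preliminaries

### 2.1 Normalization

Let $\xi$ generate the action of $\mathbb R/2\pi\mathbb Z$, and let $\iota_\xi\omega=-dH$. An *isomorphism* is an equivariant symplectomorphism preserving moment maps. Write $M^{<t}=\{H<t\}$.

Since $b_2=1$, we have $2\pi c_1=k[\omega]$ for some real $k$. Compare equivariant extensions of the two classes. Up to a common constant, the value of $kH$ on each fixed component is minus the sum of its weights. Looking at the minimum and maximum gives $k>0$. We therefore normalize $(M,\omega)$, and likewise the model $(N,\kappa)$, so that
$$[\omega]=2\pi c_1,\qquad H(F)=-(\text{sum of the weights at }F).\tag{1}$$

Corresponding fixed components then lie at the same level, and corresponding fixed spheres have the same area. A fixed $\mathbb{CP}^2$ carries a standard symplectic form [Ta], and its volume and normal bundle agree with those in the model. By the equivariant symplectic neighbourhood theorem, *corresponding fixed components of $M$ and $N$ have isomorphic neighbourhoods.*

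After reversing both actions if necessary, $N$ appears in the following table.

| Model | Fixed components, in increasing order of $H$ |
|---|---|
| $\mathbb{CP}^3$ with distinct weights; $Q$ with $0<a<b$; $V_5$; $V_{22}$ | four points, of indices $0,2,4,6$ |
| $\mathbb{CP}^3$ with $a_0<a_1<a_2=a_3$ | point, point of index 2, sphere |
| $\mathbb{CP}^3$ with weights $(0,a,a,b)$, $a<b\le 2a$; $Q$ with $(a,b)=(0,1)$ | point, sphere, point |
| $\mathbb{CP}^3$ with weights $(0,0,1,1)$; $Q$ with $(a,b)=(1,1)$ | sphere, sphere |
| $\mathbb{CP}^3$ with weights $(0,0,0,1)$ | $\mathbb{CP}^2$, point |

Distinct components lie at distinct levels. In the first row, reversal replaces $H$ by $-H$ and exchanges the indices of the two middle points. We may therefore also assume that
$$H>0\ \text{ at the point of index }4.\tag{2}$$

### 2.2 Moser's argument

Let $P$ be $N$ or some $N^{<t}$. Consider closed invariant two-forms $\omega'$ on $P$ with $\iota_\xi\omega'=-dH$. At a non-fixed point, $\omega'$ is nondegenerate exactly when its *reduced form* on $\ker dH/\mathbb R\xi$ is. A form is *basic* if it is invariant and killed by $\iota_\xi$.

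**Lemma 1.**

1. *If $\omega'+d\alpha^r$, $r\in[0,1]$, are symplectic, where $\alpha^r$ is a smooth family of basic one-forms, then they are all isomorphic.*
2. *Suppose two symplectic forms as above agree near the fixed set, and all convex combinations of their reduced forms are nondegenerate. Then they are isomorphic.*

*Proof.* In (1), the Moser vector field is invariant. It is tangent to the compact levels of $H$ because $\dot\alpha^r(\xi)=0$, so it is complete.

In (2), the difference of the forms is equivariantly closed and vanishes near the fixed set. By Kirwan injectivity [Ki], which also holds for sublevel sets, it is equivariantly exact. This says that it equals $d\alpha$ with $\alpha$ basic. Apply (1) to the linear path. ∎

### 2.3 Germs in a regular level

Let $Y$ be a regular level of $N$, and let $X=Y/S^1$ be the reduced orbifold. By Kirwan surjectivity, $H^1(X;\mathbb R)=0$, and $H^2(X;\mathbb R)$ is spanned by the reduced symplectic class and the Euler class of $Y\to X$.

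For a symplectic form $\sigma$ on $X$, let $\operatorname{Aut}(Y,\sigma)$ be the group of equivariant diffeomorphisms of $Y$ that preserve the pullback of $\sigma$. For $E\subset X$, let $Y_E\subset Y$ be its preimage.

We call $E$ *embedded* if $Y_E$ is a submanifold. An *isotopy* of embedded sets means an isotopy of these invariant submanifolds. We call $E$ *elementary* if it is a point, or if it is an embedded symplectic sphere such that $Y_E$ has at most two exceptional orbits, with different stabilizers if there are two.

A *germ* $(E,\sigma)\to(E',\sigma')$ is a germ along $Y_E$ of an equivariant diffeomorphism that takes $Y_E$ to $Y_{E'}$ and pulls $\sigma'$ back to $\sigma$.

We use the symplectic neighbourhood theorem in the following form. An equivariant diffeomorphism $Y_E\to Y_{E'}$ that is symplectic on $E$, together with an equivariant isomorphism of symplectic normal bundles covering it, is induced by a germ, unique up to isotopy. The parametric and relative versions also hold. The proof is the usual Moser argument on $X$, with vector fields lifted to $Y$ by a connection.

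**Lemma 2.** *Let $E$ be elementary.*

1. *The group of germs $(E,\sigma)\to(E,\sigma)$ is path connected. If $E$ is a sphere and $Y_E$ has no exceptional orbits, so is the subgroup of germs equal to the identity near a given orbit.*
2. *Let $\kappa_t,\sigma_t$, $t\in[0,1]$, be families of symplectic forms, with $E$ symplectic for each $\kappa_t$. Let $E_t$ be an isotopy of embedded $\sigma_t$-symplectic sets with $\int_{E_t}\sigma_t=\int_E\kappa_t$. Then any smooth family of germs $(E,\kappa_t)\to(E_t,\sigma_t)$ given for $t$ near $0$ and $1$ extends over $[0,1]$.*
3. *A path of germs $(E,\sigma)\to(E_t,\sigma)$ starting at the identity is induced by a path in $\operatorname{Aut}(Y,\sigma)$ starting at the identity.*

*Proof.* (1) It suffices to deform the induced automorphisms of $Y_E$ and its normal bundle to the identity.

If $E$ is a point, first use the circle action to make the map the identity on the orbit. What remains lies in the centralizer of a finite cyclic subgroup of $U(2)$ in $Sp(4,\mathbb R)$. This centralizer retracts onto $T^2$ or $U(2)$.

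If $E$ is a sphere, the induced area-preserving map fixes each of its at most two cone points. By the theorems of Smale and Moser, it is isotopic to the identity through such maps. Lift this isotopy using invariant connections, and retract $Sp(2,\mathbb R)$ onto $U(1)$. What remains is a pair of maps $E\to S^1$, one rotating the orbits and one the normal fibres. Both are null-homotopic. The relative statement follows in the same way, using compactly supported maps on a disc.

(2) The parametric neighbourhood theorem identifies all source and target neighbourhoods with a fixed one. Families of germs then become paths in the connected group of (1).

(3) The generating vector field projects to a symplectic vector field near $E_t$. This field is Hamiltonian, since $H^1(E_t;\mathbb R)=0$. So the generator is the horizontal lift of a Hamiltonian vector field plus a function times $\xi$. Cut off the Hamiltonian and the function. ∎

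## 3. Isotopies of curves in reduced spaces

### 3.1 Pseudoholomorphic curves in four-orbifolds

We recall the facts we need from [CR, C1, C2]. Write $G_x$ for the local group at $x\in X$. The singular set of $X$ is a finite union of points and surfaces, and these surfaces are holomorphic for every almost complex structure on $X$.

A *curve* is a closed irreducible pseudoholomorphic curve. It is *ordinary* if it is not contained in the singular set. An ordinary curve $C$ has a normalization $u:\Sigma\to X$, where $\Sigma$ is an orbifold Riemann surface of genus $g$ with cone points $z_j$ of orders $m_j\ge2$. The local group at $z_j$ acts on $u^*TX$ with weights $0\le a_j,b_j<m_j$, not both zero.

**Intersections.** For distinct curves, $C\cdot C'=\sum_{x\in C\cap C'}i_x/|G_x|$. Here the positive integer $i_x$ is the local intersection number of their full preimages in a chart at $x$.

**Adjunction.** For an ordinary curve,
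$$C^2-c_1\cdot C+2=2g+\sum_j\Big(1-\frac1{m_j}\Big)+\Delta,\qquad \Delta=\sum_{x\in C}\frac{2\delta_x}{|G_x|},\tag{3}$$
where $\delta_x$ is the delta invariant of the full preimage of $C$ in a chart at $x$. Each pair of branches contributes at least $1$ to $\delta_x$, and a branch of multiplicity $\mu$ contributes at least $\mu(\mu-1)/2$; see [MW].

**Index.** The expected real dimension of the space of curves near $C$ is $2d$, where
$$d=c_1\cdot C+g-1+\sum_j\Big(1-\frac{a_j+b_j}{m_j}\Big)\in\mathbb Z.\tag{4}$$
An ordinary curve has injective points in the smooth part of $X$, so the usual transversality argument applies. For a generic path $J_s$ with prescribed endpoints, every ordinary $J_s$-curve with $0<s<1$ has $2d+1\ge0$, and hence $d\ge0$.

We call $C$ *regular* if the linearized equation is surjective when the complex structure of $\Sigma$ is allowed to vary. A regular curve persists under all small changes of $J$.

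**Compactness.** Suppose the almost complex structures converge, and let $E_n$ be curves with fixed class and fixed topological type of domain. A subsequence converges in the Hausdorff sense to a union of curves $C_i$, and $[E_n]=\sum n_i[C_i]$ with $n_i>0$. The multiplicity $n_i$ is an integer when $C_i$ is ordinary. If the limit is a single embedded ordinary curve of multiplicity one, the convergence is smooth, by Allard's theorem [Al] in each chart.

We will use the following consequence of (3). For an ordinary curve,
$$C^2-c_1\cdot C+2\ \ge\ \sum_{x\in C}\Big(1-\frac1{|G_x|}\Big),\tag{5}$$
*with equality exactly when $C$ is an embedded sphere.* Indeed, suppose $C$ has $r$ branches at $x$, and its preimage in the chart has $R$ branches. Then $x$ contributes $r+(2\delta_x-R)/|G_x|$ to the right side of (3). Since $2\delta_x\ge R(R-1)$, this is at least $1-1/|G_x|$, with equality exactly when $R=1$ and $\delta_x=0$.

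The next lemma adapts automatic transversality [HLS, IS].

**Lemma 3.** *An ordinary curve $C$ is regular if either*

1. *$C$ is embedded and $c_1\cdot C>0$, or*
2. *$C^2<0$ and $d\ge0$.*

*Proof.* A nonzero element of the cokernel is a section $\eta$ of $K_\Sigma\otimes u^*T^*X$ that satisfies a real linear Cauchy–Riemann equation. It annihilates the variations of the complex structure of $\Sigma$, so it vanishes on the image of $du$. Thus it is a section of $K_\Sigma\otimes\nu^*$, where $\nu$ is the quotient of $u^*TX$ by the tangent line bundle of the curve, extended over the zeros of $du$. By the similarity principle, the zeros of $\eta$ are isolated and positive.

In case (1), $\deg(K_\Sigma\otimes\nu^*)=-c_1\cdot C<0$, a contradiction.

In case (2), formulas (3) and (4) give
$$C^2=d+g-1+\sum_j\frac{a_j+b_j-1}{m_j}+\Delta .$$
Hence $d=g=0$ and $\Delta<1$. A lifted branch with multiplicity $\mu$ and stabilizer of order $m$, together with its translates, contributes at least $\mu(\mu-1)/m$ to $\Delta$. So $u$ is immersed away from the $z_j$, and its multiplicity $\mu_j$ at $z_j$ is less than $m_j$.

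The leading coefficient of the lift at $z_j$ is an eigenvector of weight $\mu_j$. After exchanging $a_j$ and $b_j$ if necessary, $\mu_j=a_j$ and $\nu$ has weight $b_j$. Using (4) with $d=g=0$, we get
$$\deg(K_\Sigma\otimes\nu^*)=-c_1\cdot C+\sum_j\frac{a_j-1}{m_j}=-1+\sum_j\frac{m_j-1-b_j}{m_j}.$$
But equivariance forces $\eta$ to vanish to order at least $m_j-1-b_j$ in the chart at $z_j$. So the degree is at least the last sum, a contradiction. ∎

### 3.2 The isotopy statement

**Proposition 4.** *Let $(J,\sigma_0)$ be a Kähler structure on $X$. Let $E$ be an embedded holomorphic sphere of one of the following types.*

- *(i) $E^2<0$ and $c_1\cdot E>0$.*
- *(ii) $X$ is a holomorphic $\mathbb P(p,q)$-bundle over $\mathbb{CP}^1$, with $p\le q$ coprime, and $E$ is a fibre.*
- *(iii) $X=\mathbb P(w_1,w_2,w_3)$, with $w_1\le w_2\le w_3$ pairwise coprime, and $E=\{z_1=0\}$.*
- *(iv) $E=\{z_3=0\}\subset\mathbb P(1,1,2)$, or $E$ is a smooth conic in $\mathbb{CP}^2$.*

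*Let $\sigma_s$, $s\in[0,1]$, be any path of symplectic forms starting at $\sigma_0$. Let $E'$ be an embedded $\sigma_1$-symplectic sphere homologous to $E$, with $Y_{E'}$ equivariantly diffeomorphic to $Y_E$. Then there is an isotopy of embedded $\sigma_s$-symplectic spheres $E_s$ from $E$ to $E'$.*

*Proof.* Choose a generic path of $\sigma_s$-compatible structures $J_s$ such that $J_0=J$ and $E'$ is $J_1$-holomorphic.

If $E$ lies in the singular set, we are in case (i), and $E$ is holomorphic for every $J_s$. Then $E\cdot E'<0$ forces $E'=E$, and the constant isotopy works. So assume $E$ is ordinary.

Let $\mathcal M$ be the space of pairs $(s,C)$, where $C$ is an embedded ordinary $J_s$-sphere in class $[E]$ whose cone points have the same orders as those of $E$. In every case $c_1\cdot E>0$. By Lemma 3(1), the projection $\mathcal M\to[0,1]$ is a submersion.

In cases (i)–(iii), its fibre over $0$ is connected. It consists respectively of $E$ alone, of the fibres of the bundle, and of the zero sets of nonzero linear forms in the variables of weight $w_1$. So in these cases it suffices to prove that the projection is proper. It is then a fibre bundle with connected fibre, and has a section from $(0,E)$ to $(1,E')$.

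Let $(s_n,E_n)\in\mathcal M$, with $s_n\to s_*$ and with limit cycle $\sum n_iC_i$.

*Claim. If some component $C$ satisfies $C\cdot E<0$, then $E^2<0$ and $(s_n,E_n)\to(s_*,C)$ in $\mathcal M$.*

Since $C\cdot E=\sum n_i\,C\cdot C_i$, positivity of intersections gives $C^2<0$. If $s_*$ is $0$ or $1$, positivity also shows that $C$ is $E$ or $E'$, which is regular. Otherwise $C$ either lies in the singular set or is regular by Lemma 3(2). In each case $C$ deforms to a $J_{s_n}$-curve for large $n$. This curve meets $E_n$ negatively, so it is $E_n$. Thus $C$ has the class and domain type of $E_n$, and it is embedded by (3). This proves the claim.

*Case (i).* Since $E^2<0$, some component meets $E$ negatively, and the claim applies.

*Case (ii).* Here $E^2=0$. By the claim, all $C_i\cdot E\ge0$, so all these numbers vanish. As $b_2(X)=2$, we get $[C_i]=\lambda_i[E]$ with $\lambda_i>0$. Each $C_i$ is ordinary, because the singular set consists of sections.

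If $q>1$, let $S$ be the section with local group $\mathbb Z_q$. If $q=1$, let $S$ be any section. Then $E\cdot S=1/q$ and $C_i\cdot S\in\frac1q\mathbb Z$, so each $\lambda_i$ is an integer. Hence the limit is a single curve $C$ of multiplicity one.

This curve contains the limits of the cone points of $E_n$. These limits are distinct and have the same local groups, because the singular sections are disjoint. Equality holds in (5) for $E$, so it holds for $C$, and $C$ contains no other singular point of $X$. Thus $(s_*,C)\in\mathcal M$ and the convergence is smooth.

*Case (iii).* Put $W=w_1w_2w_3$ and $h=c_1(\mathcal O(1))$. Then $h^2=1/W$ and $c_1=(w_1+w_2+w_3)h$. A curve $C$ is dual to $eh$, where $e=W\,h\cdot C>0$.

The degree $e$ is an integer, because $\mathcal O(W)$ is a line bundle on the underlying space. If $C$ misses the $i$-th coordinate point, then $\mathcal O(W/w_i)$ is such a line bundle near $C$, and so $w_i$ divides $e$.

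Suppose a curve has degree $e<w_1$. Then $w_1\ge2$, and the curve passes through all three singular points. By (5),
$$2-\frac{e(w_1+w_2+w_3-e)}{W}\ \ge\ 3-\sum_i\frac1{w_i}.$$
This forces $\sum1/w_i>1$, so $(w_1,w_2,w_3)=(2,3,5)$ and $e=1$. The inequality then reads $51/30\ge59/30$, which is false.

Since $E$ has degree $w_1$, the limit is a single curve of multiplicity one. It passes through the singular points lying on $E$, and we conclude from (5) as in case (ii).

*Case (iv).* We use point constraints, following Gromov [Gr]. First let $X=\mathbb P(1,1,2)$, and call curves of degree one *lines*. As in case (iii), a line contains the singular point and is embedded. It is regular, with $d=1$. Hence the triples $(s,x,y)$, with $x,y$ smooth points on a common $J_s$-line, are covered by a manifold of dimension $7$ mapping to the $9$-dimensional space $[0,1]\times X^2$.

A line has intersection number $1$ with $E$. So no two points of $E$ lie on a $J_0$-line, and no two points of $E'$ lie on a $J_1$-line. By transversality, we can choose paths of three distinct smooth points $x_i(s)$, starting on $E$ and ending on $E'$, no two of which ever lie on a common $J_s$-line.

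Consider the elements of $\mathcal M$ passing through these three points. There is at most one for each $s$, since $E^2=2$. It is regular for the constrained problem, since its normal bundle twisted down at the three points has degree $-1$. A limit of such curves cannot be supported on one or two lines. The limit is therefore a single curve of degree two. The left side of (5) is zero, so this curve is an embedded sphere missing the singular point. The set of $s$ for which the constrained curve exists is thus open and closed, and these curves give the isotopy.

For conics in $\mathbb{CP}^2$, the same argument applies with five points, no three of them on a line. ∎

## 4. Automorphisms of levels near the maximum

We need the equivariant form of Gromov's theorem on compactly supported symplectomorphisms of $\mathbb R^4$. We follow his proof ([Gr], [MS, §9.5]).

**Lemma 5.** *Let $\Gamma\subset T^2$ be finite, and let $\Omega\subset\mathbb C^2$ be an invariant open set, star-shaped about $0$. The group of compactly supported $\Gamma$-equivariant symplectomorphisms of $\Omega$ is path connected.*

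*Proof.* Conjugating by dilations, we may assume that the given map $\phi$ is supported in a small polydisc in $\Omega$ with equal radii. View this polydisc as the complement of $Z=(S^2\times\{\infty\})\cup(\{\infty\}\times S^2)$ in $(S^2\times S^2,\omega_0)$, where the factors have equal area.

Join the product structure $J_0$ to $\phi_*J_0$ through invariant compatible structures $J_s$ that are standard near $Z$. For every compatible structure, the spheres in the two factor classes form transverse foliations. Let $f_s(z,w)$ be the intersection point of the vertical leaf through $(z,\infty)$ with the horizontal leaf through $(\infty,w)$. The $f_s$ are equivariant diffeomorphisms with $f_0=\mathrm{id}$ and $f_1=\phi$. They are the identity on $Z$ and near its node.

The form $f_s^*\omega_0$ is positive on both families of factor spheres, so $f_s^*\omega_0\wedge\omega_0>0$. Hence convex combinations of the two forms are symplectic. Apply Moser's argument with invariant primitives that vanish at the points of $Z$, near the node, and identically for $s=0,1$. We get equivariant symplectomorphisms $\phi_s$ from $\mathrm{id}$ to $\phi$ that are the identity on $Z$ and near the node.

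Their germs along $Z$ form a loop. By the equivariant neighbourhood theorem, the group of such germs is weakly equivalent to a product of two spaces of invariant compactly supported maps from a disc to $U(1)$. These spaces are contractible, by taking logarithms.

Contract the loop and extend the contraction by cutting off invariant Hamiltonians. This gives a loop $k_s$ of equivariant symplectomorphisms, based at the identity, with the same germs as $\phi_s$. Then $k_s^{-1}\phi_s$ is the required path. ∎

**Proposition 6.** *Let $Y$ be a regular level sufficiently close to the maximum of a model in the table, with reduced form $\sigma$. Then $\operatorname{Aut}(Y,\sigma)$ is path connected.*

*Proof.* Let $g\in\operatorname{Aut}(Y,\sigma)$. It preserves $[\sigma]$ and the Euler class, so it acts trivially on $H^2(X;\mathbb R)$.

The maximum is a point, or a sphere whose normal bundle is a sum of line bundles. By the local normal form, it has a toric neighbourhood. So $X$ is a toric orbifold, and we give it a toric Kähler structure [LT]. It is a weighted projective plane or a $\mathbb P(p,q)$-bundle over $\mathbb{CP}^1$, with $p\le q$ coprime.

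The case $p=q=1$ occurs only for the weights $(0,0,1,1)$. There the action on $Y$ is free and $X=S^2\times S^2$. The induced map of $X$ is symplectically isotopic to the identity [Gr, AM]. After lifting this isotopy, we are left with a map $X\to S^1$, which is null-homotopic.

In the other cases, we first make $g$ the identity near the preimage of a toric divisor $D$.

*Weighted projective plane.* If two weights have a common factor, let $E$ be the corresponding coordinate line. Then $Y_E$ is the fixed set of a subgroup of $S^1$, so $g(E)=E$. Otherwise take $E$ as in Proposition 4(iii). That proposition, with constant $\sigma_s$, gives a symplectic isotopy from $E$ to $g(E)$. In both cases Lemma 2 deforms $g$ to be the identity near $Y_E$. Put $D=E$.

*Bundle with $q>1$.* Let $E$ be a toric fibre. By Proposition 4(ii) and Lemma 2, we may assume that $g$ is the identity near $Y_E$. The section $S$ with local group $\mathbb Z_q$ is preserved by $g$ and meets $E$ in one point. By the relative part of Lemma 2(1), the germ of $g$ along $Y_{E\cup S}$ deforms to the identity. This deformation extends as in Lemma 2(3), because $H^1(E\cup S;\mathbb R)=0$. Put $D=E\cup S$.

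In both cases, $D$ corresponds to the union of the edges of the moment polygon that do not contain a certain vertex. Hence
$$X\setminus D=\Omega/\Gamma,\qquad Y\setminus Y_D\cong S^1\times_\Gamma\Omega,$$
where $\Omega\subset\mathbb C^2$ is a star-shaped toric domain and $\Gamma$ is the local group at that vertex.

Since $g$ is the identity outside a compact subset, it has a lift to $S^1\times\Omega$ with the same property. This lift commutes with $S^1\times\Gamma$, and it covers a compactly supported $\Gamma$-equivariant symplectomorphism of $\Omega$. Deform the latter to the identity by Lemma 5, and lift the deformation. What remains is an invariant compactly supported map $\Omega\to S^1$, which we contract using its logarithm. ∎

## 5. Proof of Theorem A

The manifolds $M$ and $N$ are isomorphic near their minima. Let $c_-<c$ be consecutive critical values, and let $F\subset N$ be the fixed component at level $c$. Assume there is an isomorphism $\Phi$ from a neighbourhood of $N^{\le t_0}$ to a neighbourhood of $M^{\le t_0}$, for some $t_0\in(c_-,c)$. We prove that
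$$N^{<c+\varepsilon}\cong M^{<c+\varepsilon}\quad\text{for some }\varepsilon>0.$$
The theorem then follows by induction.

Let $Y=H^{-1}(t_0)\subset N$ and $X=Y/S^1$. Gradient lines identify $H^{-1}[t_0,c)$ with $Y\times[t_0,c)$. The gradient flow is part of a holomorphic $\mathbb C^*$-action, so the reduced forms $\kappa_t$ are Kähler for a single complex structure $J$ on $X$. By the Duistermaat–Heckman theorem and §2.3, their classes depend affinely on $t$ and span $H^2(X;\mathbb R)$.

We define a set $E\subset X$. If $F$ is not the maximum, $E$ corresponds to the gradient lines that converge to $F$. By the table, there are five cases.

- **(a)** $F$ is a point of index 2. Then $X$ is a weighted projective plane and $E$ is a point.
- **(b)** $F$ is a non-extremal sphere. Then either $E=\{z_3=0\}\subset\mathbb P(a,a,b)$ with $a>1$, or $(X,E)$ is of type (iv) in Proposition 4.
- **(c)** $F$ is a point of index 4, with weights $(-p,-q,r)$. Then $E=\mathbb P(p,q)$, with normal bundle $\mathcal O(-r)$. So $E^2=-r/(pq)<0$. Also $c_1\cdot E=(p+q-r)/(pq)>0$, by (1) and (2). This is type (i).
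- **(d)** $F$ is a maximal sphere. Then $X$ is a $\mathbb P(p,q)$-bundle over $F$, and we let $E$ be a fibre. This is type (ii).
- **(e)** $F$ is a maximal point. Then $X$ is a weighted projective plane, and we put $E=\emptyset$.

In (a)–(c), put $T=c$. In (d) and (e), $T<c$ will be a number close to $c$.

Put $X^\circ=X\setminus E$. For small $\varepsilon$, the gradient lines over $X^\circ$ continue up to level $T+\varepsilon$. So $\kappa_t$ is a smooth family of Kähler forms on $(X^\circ,J)$ for $t_0\le t<T+\varepsilon$.

### Step 1. A diffeomorphism that is symplectic on the reduced spaces near $E$

We construct an equivariant level-preserving diffeomorphism $G:N^{<T+\varepsilon}\to M^{<T+\varepsilon}$ and a neighbourhood $U$ of $E$ with the following properties. The form $\omega'=G^*\omega$ equals $\kappa$ near $N^{\le t_0}$, and its reduced forms equal $\kappa_t$ over $U$. In (a)–(c), it also equals $\kappa$ near $F$ and near the gradient lines leaving $F$.

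Let $\Psi$ be an isomorphism from a neighbourhood of $F$ to a neighbourhood of the corresponding component of $M$. Choose an invariant gradient-like vector field on $M$ that equals $\Phi_*\nabla H$ near $M^{\le t_0}$ and $\Psi_*\nabla H$ near $\Psi(F)$. Its flow, together with $\Phi$, identifies the part of $M$ over $[t_0,c)$ with $Y\times[t_0,c)$.

Let $\sigma_t$ be the resulting reduced forms on $X$. They equal $\kappa_t$ for $t$ near $t_0$, so $[\sigma_t]=[\kappa_t]$ for all $t$. In case (e), this identification is the required $G$.

In the other cases, choose $t_1<T$ close to $c$. Since $\Psi$ preserves flow lines, it has the form
$$\Psi(y,t)=(\psi(y),t)$$
for $y$ near $Y_E$ and for $t<c$ near or above $t_1$. Here $\psi$ is independent of $t$, and $\psi^*\sigma_t=\kappa_t$. When $E$ is a curve, $E$ and $\psi(E)$ therefore pair equally with $[\kappa_t]$ for an interval of values of $t$. So they are homologous.

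There is an isotopy of embedded $\sigma_t$-symplectic sets $E_t$, $t\in[t_0,t_1]$, from $E$ to $\psi(E)$:

- In (a), the points of a weighted projective plane with a given stabilizer form a connected set.
- In (b) with $a>1$, the set $Y_E$ is the fixed set of $\mathbb Z_a$. So $\psi(E)=E$, and the constant isotopy works.
- In all other cases, apply Proposition 4.

We may take $E_t$ constant near both ends. Lemma 2(2) gives germs $\psi_t:(E,\kappa_t)\to(E_t,\sigma_t)$ that equal the identity near $t_0$ and $\psi$ near $t_1$. By equivariant isotopy extension, they extend to equivariant diffeomorphisms $g_t$ of $Y$, with $g_t=\mathrm{id}$ near $t_0$ and $g_t$ constant near $t_1$. Put $g_t=g_{t_1}$ for $t\ge t_1$, and define
$$G(y,t)=(g_t(y),t),$$
with $G=\Phi$ below level $t_0$. This completes case (d).

In (a)–(c), the set $\psi(Y_E)$ corresponds exactly to the flow lines converging to $\Psi(F)$. So the formula for $G$ makes sense up to level $c+\varepsilon$ for $y\notin Y_E$. For small $U$ and $\varepsilon$, it agrees with $\Psi$ on the gradient lines over $U$ above level $t_1$. Extend $G$ by $\Psi$ over $F$ and the gradient lines leaving $F$. The result has the stated properties.

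We also need primitives. The closed forms $\omega'_t-\kappa_t$ on $X^\circ$ vanish on $U\setminus E$, so they extend by zero to $X$. They are exact for $t<c$. In (a)–(c) they are exact for $t\ge c$ as well. Indeed, above level $t_1$ the closed basic form $\omega'-\kappa$ is supported over $X\setminus U$. It thus defines a closed form on $X\times(t_1,c+\varepsilon)$, whose restrictions to the slices are cohomologous.

Take $U$ tubular, so that $H^1(U;\mathbb R)=0$. After shrinking $U$, we can write
$$\omega'_t=\kappa_t+d\beta_t,\tag{6}$$
where $\beta_t$ is smooth in $t$, vanishes on $U$, and is zero for $t$ near $t_0$.

Finally, shrinking $U$ once more, choose a smooth family of almost complex structures $J_t$ such that $\omega'_t$ tames $J_t$ on $X^\circ$. We require $J_t=J$ on $U$, and $J_t=J$ everywhere for $t$ near $t_0$.

### Step 2. Inflation in the model

**Lemma 7.** *Let $t_0\le s<t\le T$. There are $\lambda>0$ and a one-form $\gamma$, compactly supported in $X^\circ$, such that $\kappa_t+d\gamma$ is Kähler on $X^\circ$ and equals $\lambda\kappa_s$ outside $U$.*

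*Proof.* Put $\theta_t=\kappa_{t_0}+(t-t_0)\dot\kappa_{t_0}$. This is a smooth closed $(1,1)$-form on all of $X$. We first show that
$$\kappa_t=\theta_t+dd^cu_t\quad\text{on }X^\circ,\quad\text{with }u_t\text{ bounded}.\tag{7}$$

We use the Legendre transform description of Kähler reduction (cf. [BG]). Locally on $X$, and up to a finite cover, the union of the $\mathbb C^*$-orbits is $\mathbb C^*\times B$ for a ball $B$. Let $w$ be the coordinate on $\mathbb C^*$, put $\rho=\log|w|$, and normalize $d^c$ by $d^c\rho=d\arg w$. We can write $\kappa=dd^cf(\rho,x)$ with $H=\partial_\rho f$.

If level $t$ is the graph $\rho=\rho_t(x)$, then $\kappa_t=dd^c\big(f(\rho_t,x)-t\rho_t\big)$. Hence $\dot\kappa_t=-dd^c\rho_t$. The difference $\tau_t=\rho_t-\rho_{t_0}$ is globally defined: it is the time taken by the gradient flow from level $t_0$ to level $t$. So the identity in (7) holds with
$$u_t=-\int_{t_0}^t\tau_v\,dv=-\int_{t_0}^t\frac{t-v}{|\nabla H|^2}\,dv,$$
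where $\nabla H$ is evaluated at level $v$ on the gradient line. Since $H$ is Morse–Bott, $c-H\le \mathrm{const}\cdot|\nabla H|^2$ on $H^{-1}[t_0,c]$. So $u_t$ is bounded, even for $t=c$.

Next we show that, when $E$ is a curve,
$$[\theta_t]=\lambda[\kappa_s]+\mu[E]\quad\text{for some }\lambda,\mu>0.\tag{8}$$
In (a) and (b), $b_2(X)=1$ and $[\theta_t]$ is $t-\min H$ times a fixed Kähler class. This proves (8) in case (b).

In (c) and (d), $b_2(X)=2$. Since the classes $[\kappa_t]$ span, $[\theta_c]\ne0$. Write $[\theta_c]=\lambda_0[\kappa_s]+\mu_0[E]$. The area of $E$ tends to zero as $t\to c$, and $[\theta_c]$ is a limit of Kähler classes. Therefore
$$[\theta_c]\cdot E=0,\qquad [\theta_c]\cdot[\kappa_s]\ge0.$$
These give $\lambda_0,\mu_0>0$ in (c), and $\lambda_0=0<\mu_0$ in (d). Interpolating between $[\kappa_s]$ and $[\theta_c]$ gives (8), since $t<c$ in (d).

Now we find a smooth function $\varphi_0$ on $X^\circ$, tending to $-\infty$ at $E$, such that $\theta_t+dd^c\varphi_0$ is Kähler on $X^\circ$ and equals $\lambda\kappa_s$ outside $U$.

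- If $E$ is a curve, use (8), the Poincaré–Lelong formula and the $dd^c$-lemma on the Kähler orbifold $X$. They give $\theta_t+dd^c\varphi_0=\lambda\kappa_s$ on $X^\circ$, where $\varphi_0$ is $\frac{\mu}{2\pi}\log\|z\|$ plus a smooth function, and $z$ is a section defining $E$.
- In (a) and (e), $[\theta_t]=\lambda[\kappa_s]$ for some $\lambda>0$, and the $dd^c$-lemma gives a smooth potential. In (a), add to it a small positive multiple of $\log|z|$, cut off inside $U$, where $z$ is a linearizing holomorphic chart centred at $E$.

Put $\varphi=\varphi_0-u_t$. By (7), $\varphi\to-\infty$ at $E$, and $\kappa_t+dd^c\varphi=\theta_t+dd^c\varphi_0$.

Choose a smooth convex function $\chi$ with $0\le\chi'\le1$, constant near $-\infty$, and equal to the identity on a neighbourhood of $\varphi(X\setminus U)$. Let $\gamma=d^c(\chi\circ\varphi)$. It has compact support in $X^\circ$, and
$$\kappa_t+d\gamma=(1-\chi')\,\kappa_t+\chi'\,(\kappa_t+dd^c\varphi)+\chi''\,d\varphi\wedge d^c\varphi .$$
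This form is Kähler, and it equals $\lambda\kappa_s$ outside $U$. ∎

### Step 3. Deforming $\omega'$ to $\kappa$

For $r\in[0,1]$ and $t\in[t_0,T+\varepsilon)$, put $s=t_0+r(t-t_0)$. Let $\mathcal K(r,t)$ be the set of compactly supported one-forms $\gamma$ on $X^\circ$ such that $\kappa_t+d\gamma$ tames $J_s$. These sets are convex, and they have three further properties.

*Special elements.* We have $0\in\mathcal K(r,t)$ if $r=0$ or if $t$ is near $t_0$. By (6), $\beta_t\in\mathcal K(1,t)$.

*They are nonempty for $t\le T$.* It remains to consider $s<t$. Take $\lambda$ and $\gamma$ from Lemma 7. The form $\kappa_t+d(\gamma+\lambda\beta_s)$ is Kähler on $U\setminus E$, where $J_s=J$. Outside $U$ it equals $\lambda\omega'_s$. So $\gamma+\lambda\beta_s\in\mathcal K(r,t)$.

*An element $\gamma\in\mathcal K(r,t)$ lies in $\mathcal K(r',t')$ for all nearby $(r',t')$.* Taming is an open condition on the compact set $\operatorname{supp}\gamma\cup(X\setminus U)$. Off this set, the condition says only that $\kappa_{t'}$ tames $J$, which always holds.

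Now use a finite partition of unity near the compact set $[0,1]\times[t_0,T]$, and decrease $\varepsilon$. We obtain a smooth family $\gamma_{r,t}\in\mathcal K(r,t)$, supported in a fixed compact subset of $X^\circ$ and vanishing for $t$ near $t_0$. By convexity, we can also arrange $\gamma_{0,t}=0$.

For each $r$, pull back the family $(\gamma_{r,t})_t$ along the gradient lines and extend it by zero. This gives a smooth basic one-form $\alpha^r$ on $N^{<T+\varepsilon}$ that vanishes near the fixed set.

Over $X^\circ$, the reduced forms of $\kappa+d\alpha^r$ are $\kappa_t+d\gamma_{r,t}$, which are nondegenerate. Elsewhere $\kappa+d\alpha^r=\kappa$. So these forms are symplectic, and Lemma 1(1) gives $\kappa\cong\kappa+d\alpha^1$.

The forms $\kappa+d\alpha^1$ and $\omega'$ agree near the fixed set. Their reduced forms at level $t$ both tame $J_t$ over $X^\circ$, and they coincide elsewhere. Lemma 1(2) gives $\kappa+d\alpha^1\cong\omega'$. Composing with $G$, we obtain an isomorphism
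$$\Phi':N^{<T+\varepsilon}\to M^{<T+\varepsilon}.$$
In cases (a)–(c), $T=c$, and the inductive step is complete.

### Step 4. Closing up at the maximum

In cases (d) and (e), take $T$ so close to $c$ that Proposition 6 applies at level $T$, and $\Psi$ is defined on a neighbourhood of $\{H\ge T\}$. For $t$ near $T$,
$$\Phi'^{-1}\Psi(y,t)=(h_t(y),t),\qquad h_t\in\operatorname{Aut}(Y,\kappa_t).$$
By Proposition 6, we can fix a smooth path from the identity to $h_T$ in $\operatorname{Aut}(Y,\kappa_T)$.

For small $\delta>0$, define a smooth family $\hat h_t$, $|t-T|\le\delta$, as follows. On $[T-\delta,T]$ it runs through the fixed path and is constant near both ends. On $[T,T+\delta]$ it equals $h_{\ell(t)}$, where $\ell$ is a smooth self-map of this interval with $\ell(t)=T$ near $T$ and $\ell(t)=t$ near $T+\delta$.

Define an equivariant level-preserving diffeomorphism $\hat G:N\to M$ by
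$$\hat G=\begin{cases}\Phi'&\text{where }H\le T-\delta,\\ (y,t)\mapsto\Phi'(\hat h_t(y),t)&\text{where }|H-T|\le\delta,\\ \Psi&\text{where }H\ge T+\delta.\end{cases}$$

The form $\hat G^*\omega$ equals $\kappa$ outside the middle region. In that region its reduced forms are $\hat h_t^*\kappa_t$. As $\delta\to0$, both these forms and the forms $\kappa_t$ converge uniformly to $\kappa_T$. So for small $\delta$, their convex combinations are nondegenerate.

By Lemma 1(2), $(N,\hat G^*\omega)$ is isomorphic to $(N,\kappa)$. Hence $M$ is isomorphic to $N$. This proves Theorem A. ∎
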